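\documentclass[12pt,centertags]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\T}{\mathfrak{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dvh}{\operatorname{div}_H}

\title{Optimal regularity of the singular $p$-Laplace equation\\ on Heisenberg and Carnot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal interior regularity of $p$-harmonic functions, for all $1<p<2$, in the first Heisenberg Group and in every non-Abelian Carnot group with two generators, of any step. The horizontal Hessian is bounded, its antisymmetric part is H\"older continuous, and its symmetric part can be discontinuous. In the first Heisenberg Group the full Euclidean gradient is therefore H\"older continuous. The same holds with three generators if $p\geq4/3$, and with any number of generators if $p$ is close to $2$. The remaining cases are reduced to a Euclidean conjecture.
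\end{abstract}

\maketitle

\section{Introduction}

The gradient of a $p$-harmonic function in $\R^m$ is H\"older continuous, see \cite{Ural,Dib,Lewis}. In the plane, the best possible regularity was found by Iwaniec-Manfredi \cite{IM}; for $1<p<2$, their theorem shows that solutions have H\"older continuous second derivatives. Behn-Diening-Nowak \cite[Conjecture 1.1]{BDN} conjecture that the second derivatives are continuous in every dimension.

This paper studies the best possible regularity for the sub-elliptic equation
\begin{equation}\label{eq}
\dvh\big(|\X u|^{p-2}\X u\big)=0,\qquad 1<p<2,
\end{equation}
in a domain of a Carnot group $\G$. Here $\X u=(X_1u,\ldots,X_mu)$ is the horizontal gradient and $m$ is the rank of $\G$. We write $\X\X u=(X_iX_ju)_{ij}$ for the horizontal Hessian and $\T u$ for the vector of derivatives along the second layer, that is, along the commutators $[X_i,X_j]$. In the Heisenberg Group $\hh^n$ we have $m=2n$, and $\T u$ is the vertical derivative.

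The linear theory originates with H\"ormander \cite{Hor}, and the uniformly elliptic quasilinear theory with Capogna \cite{Cap97,Cap99}. For degenerate equations in $\hh^n$, after the contributions \cite{Dom,DM05,MM,MZZ}, the H\"older continuity of $\X u$ was established by Zhong \cite{Zhong} and Mukherjee-Zhong \cite{MZ}. It was extended to Lieberman's growth conditions by Mukherjee \cite{Muk}, and to vector fields of step two by Citti-Mukherjee \cite{CM}. The H\"older exponent in these results is not explicit, and the regularity of the vertical derivative is expressly left aside in \cite{Muk}. For the Hessian, integral estimates are given in \cite{DM05,LPZ}. H\"older continuity of the full gradient is proved in \cite{MM,MZZ} for non-degenerate equations.

Every $p$-harmonic function on $\R^m$ gives a solution of \eqref{eq}, so a bound for $\X\X u$ must rest on a Euclidean fact. We use the following one.
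\begin{itemize}
\item[(E)] There are $C,\beta>0$ such that every bounded $p$-harmonic function $v$ in $B_1\subset\R^m$ with $\nabla v(0)=0$ satisfies $\osc_{B_r}v\leq Cr^{2+\beta}\osc_{B_1}v$ for $0<r\leq1$.
\end{itemize}
It holds in the following cases, see Section \ref{sec:prev} and the Appendix:
\begin{equation}\label{cases}
m=2,\ \ 1<p<2;\qquad m=3,\ \ 4/3\leq p<2;\qquad m\geq4,\ \ 2-\eps_m<p<2,
\end{equation}
where $\eps_m>0$ depends only on $m$. Our first result is the following.

\begin{Thm}\label{thm:main}
Let $\G$ be a Carnot group of rank $m$ and arbitrary step. Suppose that $m$ and $p$ are as in \eqref{cases} or, more generally, that $1<p<2$ and {\rm(E)} holds. Then for every weak solution $u$ of \eqref{eq}, $\X u$ is locally Lipschitz and $\T u$ is locally H\"older continuous. There are $C>0$ and $\beta\in(0,1)$, depending only on $\G$ and $p$, such that
\begin{equation}\label{main}
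\|\X\X u\|_{L^\infty(B_{r/2})}+r^\beta[\T u]_{C^{0,\beta}(B_{r/2})}\leq \frac{C}{r^2}\osc_{B_r}u
\end{equation}
for every ball $B_r$ compactly contained in the domain.
\end{Thm}

In step two, $\X u$ and $\T u$ determine the Euclidean gradient, so we obtain the following.

\begin{Cor}
If in addition $\G$ has step two, weak solutions belong to the Euclidean class $C^{1,\beta/2}_{\rm loc}$. In particular this holds in $\hh^1$ for all $1<p<2$.
\end{Cor}

The second result shows that \eqref{main} cannot be improved to continuity of the Hessian. Thus the theorem of Iwaniec-Manfredi and the conjecture of \cite{BDN} fail as soon as the vector fields do not commute.

\begin{Thm}\label{thm:sharp}
In every non-Abelian Carnot group and for every $1<p<2$, equation \eqref{eq} has a weak solution whose horizontal Hessian is not continuous.
\end{Thm}

The difficulty in Theorem \ref{thm:main} is that two is exactly the degree of the coordinates of the second layer, which are solutions. Compactness arguments therefore lose an arbitrarily small power, and in step three or more the second layer does not commute with the equation. We first compare central increments of lengths $h$ and $2h$, with an error that is a power of $h$. This allows us to approximate a solution near a critical point by solutions on the quotient of step two, up to errors of order higher than two. On that quotient we prove that $\T u$ is H\"older continuous. The singular weight $|\X u|^{p-2}$ can be controlled there because $\T u$ is the curl of $\X u$, so that $\X u$ cannot be small on a large set where $\T u$ is not small. The H\"older estimate makes the losses at different scales summable.

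Several ingredients are adapted from earlier work. Differences in central directions are used in \cite{Cap97,Cap99,Dom}. Inequality \eqref{boch} is a Caccioppoli inequality of the type used in \cite{Zhong}, and the use of convex functions of a vector of solutions goes back to \cite{LU}. The passage from an almost optimal estimate to an optimal one by comparing two scales follows \cite[Section 5]{Muk}.

Section \ref{sec:pre} contains the preliminaries. Section \ref{sec:grad} treats central increments and approximation on quotients; there we also prove the H\"older continuity of $\X u$, for which we know of no reference beyond step two. Section \ref{sec:two} deals with groups of step two. Theorems \ref{thm:main} and \ref{thm:sharp} are proved in Section \ref{sec:final}.

\section{Preliminaries}\label{sec:pre}

Throughout, $1<p<2$. Constants depend only on $\G$, $p$ and the parameters in the statement being proved.

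\subsection{Carnot Groups}
We refer to \cite{BLU,FS} for the facts below. The Lie algebra of $\G$ is $V_1\oplus\dots\oplus V_s$, with $[V_1,V_j]=V_{j+1}$ and $V_{s+1}=0$. The left invariant fields $X_1,\dots,X_m$ are an orthonormal basis of $V_1$. We use exponential coordinates, in which the identity is $0$ and Lebesgue measure is left and right invariant. Balls and H\"older spaces refer to the Carnot-Carath\'eodory metric $d$. We put $|x|=d(0,x)$ and write $rx$ for the dilation by $r>0$; then $|B_r|=cr^Q$. On bounded sets, the Euclidean distance $d_E$ satisfies $C^{-1}d_E\leq d\leq Cd_E^{1/s}$.

We fix a basis $T_l$ of $V_2$ with $|e^{T_l}|=1$ and put $\T u=(T_lu)_l$, so that $|\T u|\leq C|\X\X u|$. Integration along a shortest horizontal curve from $0$ to $c$ gives, for compactly supported $\phi$ and $1\leq q<\infty$,
\begin{equation}\label{transl}
\|\phi(\cdot\,c)-\phi\|_{L^q}\leq|c|\,\|\X\phi\|_{L^q}.
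\end{equation}

Let $\G_k=\G/\exp(V_{k+1}\oplus\dots\oplus V_s)$, so that $\G_1=\R^m$. The projection $\pi_k:\G\to\G_k$ maps $B_r$ onto the ball of radius $r$ in $\G_k$. We identify functions on $\G_k$ with their lifts. In the coordinates $(y,\zeta)\in\G_{s-1}\times V_s$ we have
\begin{equation}\label{coord}
X_i=X_i'+b_i(y)\cdot\nabla_\zeta,\qquad (y,\zeta)e^Z=(y,\zeta+Z)\quad\text{for }Z\in V_s,
\end{equation}
where the $X_i'$ are the horizontal fields of $\G_{s-1}$ and the $b_i$ are polynomials.

Let $\A(\xi)=|\xi|^{p-2}\xi$. A \emph{solution} is a function $u$ with $u,\X u\in L^p_{\rm loc}$ and $\int\A(\X u)\cdot\X\phi=0$ for all test functions $\phi$. Solutions are preserved by left translations, dilations, and the addition of or multiplication by constants. If $c\in\exp V_s$, then $c$ is central and $u(\cdot\,c)$ is a solution. By \eqref{coord} and Fubini's theorem, a function on $\G_k$ is a solution if and only if its lift is.

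\subsection{Previous Results}\label{sec:prev}
By \cite{CDG}, solutions satisfy
\begin{equation}\label{hold}
\|u\|_{C^{0,\alpha_0}(B_{1/2})}\leq C\|u\|_{L^p(B_1)}
\end{equation}
for some $\alpha_0>0$. The same estimate holds for linear uniformly elliptic horizontal equations in divergence form. By \cite{Cap99,DM09}, a solution is smooth on any open set where $|\X u|$ is bounded above and bounded away from zero. Interior estimates stated on $B_{1/2}$ extend to any compact subset of $B_1$ by covering.

For bounded solutions $u$ and bounded, compactly supported Sobolev functions $\phi\geq0$, the test function $\phi^pu$ gives
\begin{equation}\label{cacc}
\int\phi^p|\X u|^p\leq C\int|u|^p|\X\phi|^p.
\end{equation}
Since $p<2$, we have $|\A(\xi)-\A(\xi')|\leq C|\xi-\xi'|^{p-1}$ and
\[
|\A(\xi)-\A(\xi')|^{\frac p{p-1}}+(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2\leq C(\A(\xi)-\A(\xi'))\cdot(\xi-\xi').
\]
Let $u,v$ be solutions, $z=(u-v-t)^+$ with $t\in\R$, and $\Gamma=|\X u|+|\X v|$. Testing the difference of the equations with $\eta^pz$, where $\eta$ is a cut-off function, gives
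\begin{equation}\label{diff}
\int\eta^p\,\Gamma^{p-2}|\X z|^2\leq C\int|\X\eta|^pz^p .
\end{equation}
By H\"older's inequality,
\begin{equation}\label{diffp}
\int\eta^p|\X z|^p\leq\Big(\int\eta^p\Gamma^{p-2}|\X z|^2\Big)^{p/2}\Big(\int\eta^p\Gamma^p\Big)^{1-p/2}.
\end{equation}
By \eqref{hold}--\eqref{diffp}, a locally bounded sequence of solutions has a subsequence converging to a solution, locally uniformly and with gradients converging in $L^p_{\rm loc}$.

In $\R^m$ we use the classical interior $C^{1,\alpha}$ estimate \cite{Dib,Lewis}. The stronger estimate $\|v\|_{C^{2,\beta}(B_{1/2})}\leq C\|v\|_{L^\infty(B_1)}$, for some $\beta>0$, is proved in \cite[Theorem 1.1]{MSTU} for $m=2$, $1<p<2$. It is proved in \cite[Theorems 1.2, 4.9 and Corollary 4.10]{BDN} for $m=3$, $4/3\leq p<2$. This estimate implies (E). Indeed, if $\nabla v(0)=0$ and $S=D^2v(0)$, then by rescaling $x\cdot Sx$ is $p$-harmonic, so $|Sx|^2\tr S=(2-p)\,x\cdot S^3x$. Every nonzero eigenvalue of $S$ thus equals $\tr S/(2-p)$. If $S\neq0$, its rank would be $2-p$, which is not an integer. Hence $S=0$.

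\section{H\"older continuity of the horizontal gradient}\label{sec:grad}

The results of this section include the following, which does not require (E).

\begin{Thm}\label{thm:grad}
There is $\alpha>0$ such that every bounded solution in $B_1$ satisfies $\|\X u\|_{C^{0,\alpha}(B_{1/2})}\leq C\osc_{B_1}u$.
\end{Thm}

\subsection{Central increments}

\begin{Lem}\label{lem:half}
Let $\iota\in\{0,1\}$ and $0<\gamma<\iota+p/(2-p)$. Let $u$ be a solution in $B_1$ with $|u|\leq1$, and with $|\X u|\leq1$ if $\iota=1$. Then for $c\in\exp V_s$ with $|c|\leq1/8$,
\[
u(c)-u(0)\leq\frac12\sup_{x\in B_{1/2}}\big(u(xc^2)-u(x)\big)+C|c|^\gamma .
\]
\end{Lem}

\begin{proof}
We may assume that $r=|c|>0$ is small. Let $2\ell$ be the supremum on the right and $w=u(\cdot\,c)-u-\ell$. Then
\begin{equation}\label{alt}
w(x)+w(xc)\leq0\qquad\text{for }x\in B_{1/2}.
\end{equation}
Put $M=r^\gamma$ and suppose that $w(0)\geq2M$. Let $N\geq2$ be an integer to be chosen, and $R_j=\frac14(1-\frac j{2N})$. For $0\leq j\leq N$ take cut-off functions $\eta_j$ supported in $B_{R_j}$, equal to $1$ on $B_{R_{j+1}}$, with $|\X\eta_j|\leq CN$. Set
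\[
\phi_j=\eta_j(w-jM/N)^+,\qquad Y_j=\int|\X\phi_j|^p,\qquad\Gamma=|\X u|+|\X u(\cdot\,c)|.
\]
By \eqref{alt}, $\phi_j(xc)=0$ whenever $\phi_j(x)>0$. Hence \eqref{transl} gives
\begin{equation}\label{poin}
\int\phi_j^p\leq r^pY_j,\qquad\int\Gamma^p\phi_j^p\leq Cr^{\iota p}Y_j .
\end{equation}
The second inequality follows from the first if $\iota=1$, and from \eqref{cacc} if $\iota=0$.

Let $z=(w-(j+1)M/N)^+$. On the support of $\eta_{j+1}$ we have $z\leq\phi_j$, and $\phi_j\geq M/N$ where $z>0$. For any $\lambda>0$,
\[
|\X z|^p\leq\lambda^{2-p}\Gamma^{p-2}|\X z|^2+\lambda^{-p}\Gamma^p\chi_{\{z>0\}},
\]
as one sees by comparing $|\X z|$ with $\Gamma/\lambda$. Therefore \eqref{diff} and \eqref{poin} yield
\[
Y_{j+1}\leq C_N\big[(1+\lambda^{2-p})r^p+(\lambda M)^{-p}r^{\iota p}\big]Y_j .
\]
Take $\lambda=r^{\iota-\gamma'}$, with $\gamma<\gamma'<\iota+p/(2-p)$. The bracket is then at most $3r^\delta$, where $\delta>0$ does not depend on $N$. Since $Y_0\leq C_N$ by \eqref{cacc}, we get $\int\phi_N^p\leq C_Nr^{N\delta}$.

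On the other hand, \eqref{hold} shows that $w\geq3M/2$ in a ball about $0$ of radius $M^{1/\alpha_0}/C$. So $\int\phi_N^p\geq r^{\gamma(p+Q/\alpha_0)}/C$. This is a contradiction if we fix $N$ large and then take $r$ small.
\end{proof}

For a left invariant field $Z$ and $h>0$, we write $\Delta^Z_hu(x)=(u(xe^{hZ})-u(x))/h$.

\begin{Cor}\label{cor:half}
Let $u,\iota,\gamma$ be as in Lemma \ref{lem:half}, and let $Z\in V_s$ with $|e^Z|=1$. There are $\nu,h_0>0$ such that for $x\in B_{1/2}$, $0<H\leq h_0$ and $j\geq1$,
\begin{equation}\label{iter}
\Delta^Z_{2^{-j}H}u(x)\leq\sup_{B_{CH^\nu}(x)}\Delta^Z_Hu+C\sum_{i=1}^j(2^{-i}H)^{\gamma/s-1}.
\end{equation}
If moreover $\gamma<s$, then
\begin{equation}\label{central}
|u(xc)-u(x)|\leq C|c|^\gamma\qquad\text{for }c\in\exp V_s\text{ and }x,xc\in B_{1/2}.
\end{equation}
\end{Cor}

\begin{proof}
Note that $|e^{hZ}|=h^{1/s}$. Apply Lemma \ref{lem:half}, with a slightly larger exponent, to $u$ rescaled from the ball $B_{h^\nu}(x)$. If $\nu$ is small, we get for $x\in B_{3/4}$ and small $h$
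\[
\Delta^Z_hu(x)\leq\sup_{B_{h^\nu}(x)}\Delta^Z_{2h}u+Ch^{\gamma/s-1}.
\]
The radii $(2^{-i}H)^\nu$ have sum at most $CH^\nu$, so iteration gives \eqref{iter}. For \eqref{central}, apply \eqref{iter} to $\pm u$ with $H\in(h_0/2,h_0]$; the sum is now controlled by its last term.
\end{proof}

\subsection{The perturbation argument}

\begin{Lem}\label{lem:quot}
Let $s\geq2$. There are $a,\vartheta>0$ with the following property. Let $u$ be a solution in $B_1$ with $|u|\leq1$, and suppose that $|u(xc)-u(x)|\leq\eps\leq1$ whenever $c\in\exp V_s$ and $x,xc\in B_{1/2}$. Then there is a solution $v$ on $\G_{s-1}$, defined in $B_a$, with $|u-v|\leq C\eps^\vartheta$ in $B_a$.
\end{Lem}

\begin{proof}
We use \eqref{coord} and denote balls of $\G_{s-1}$ by $B'$. Choose $a,b>0$ with
\[
B'_{3a}\times\{|\zeta|<4b\}\subset B_{1/2},\qquad B_a\subset U:=B'_{2a}\times\{|\zeta|<b\},
\]
where $|\zeta|$ is here a Euclidean norm. By \eqref{cacc}--\eqref{diffp},
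\[
\|\X u(\cdot\,e^Z)-\X u\|_{L^p(U)}\leq C\eps^{p/2}\qquad\text{for }Z\in V_s,\ |Z|<2b.
\]
Take a smooth $\chi(\zeta)\geq0$ supported in $\{|\zeta|<b\}$ with integral $1$, and let $\bar u(y)=\int u(y,\zeta)\chi\,d\zeta$. Integration by parts gives
\[
X_i'\bar u=\int(X_iu)\chi\,d\zeta+\int\big(u(y,\zeta)-u(y,0)\big)\,b_i\cdot\nabla\chi\,d\zeta .
\]
Hence $\|\X\bar u-\X u\|_{L^p(U)}\leq C\eps^{p/2}$.

Let $v$ minimize the $p$-energy in $B'_{2a}$ with boundary values $\bar u$, and put $\varphi=v-\bar u$. Then $|v|\leq1$ and $\|\X(\varphi\chi)\|_{L^p(U)}\leq C$. We test the equation of $u$ with $\varphi\chi$ and use $\int X_i\chi\,d\zeta=0$ to get
\[
\Big|\int_{B'_{2a}}\A(\X\bar u)\cdot\X\varphi\,dy\Big|=\Big|\int_U\big(\A(\X\bar u)-\A(\X u)\big)\cdot\X(\varphi\chi)\Big|\leq C\eps^{p(p-1)/2}.
\]
The equation of $v$, the monotonicity of $\A$ and Poincar\'e's inequality now give $\|\varphi\|_{L^p}\leq C\eps^{p(p-1)/4}$. Since $\varphi$ is uniformly H\"older continuous in $B'_{3a/2}$ by \eqref{hold}, we get $|\varphi|\leq C\eps^\vartheta$ in $B'_a$. Finally, $|u-\bar u|\leq\eps$ in $U$.
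\end{proof}

The next two lemmas have a parameter $k\in\{1,2\}$, and use \eqref{central} with $\iota=k-1$. For $k=2$ their proofs rely on Theorem \ref{thm:grad}, which supplies the gradient bound required in \eqref{central}. The proof of that theorem uses only the case $k=1$.

\begin{Lem}\label{lem:almost}
Let $k=1$, or let $k=2$ and assume {\rm(E)}. Let $0<\eps<1$, and let $u$ be a solution with $\osc_{B_1}u\leq1$. Then $\osc_{B_r}u\leq Cr^{k-\eps}$ for $0<r\leq1$, provided that $r\geq|\X u(0)|$ if $k=2$.
\end{Lem}

\begin{proof}
Otherwise there are solutions $u_j$ and admissible radii $r_j$ with
\[
L_j=\sup_{r_j\leq r\leq1}r^{\eps-k}\osc_{B_r}u_j\to\infty.
\]
Increasing $r_j$, we may assume that the value at $r=r_j$ is at least $L_j/2$; this forces $r_j\to0$. A subsequence of $(u_j(r_jx)-u_j(0))/(L_jr_j^{k-\eps})$ converges to a non-constant solution $v$ on $\G$, with $\osc_{B_R}v\leq R^{k-\eps}$ for $R\geq1$. If $k=2$, Theorem \ref{thm:grad} also gives $\X v(0)=0$.

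If $s\geq2$, then \eqref{central} applies with $\gamma=k-\eps/2$. For fixed $x$ and $c\in\exp V_s$, we obtain
\[
|v(xc)-v(x)|\leq CR^{k-\eps}(|c|/R)^\gamma\to0\qquad\text{as }R\to\infty.
\]
So $v$ is a solution on $\G_{s-1}$. Repeating the argument, $v$ is $p$-harmonic on $\R^m$. It is then constant, by the Euclidean Lipschitz estimate if $k=1$ and by (E) if $k=2$. This is a contradiction.
\end{proof}

\begin{Lem}\label{lem:approx}
Let $k\in\{1,2\}$. There are $\eps_0,\delta>0$ with the following property. Let $0<r\leq1$, and let $u$ be a solution in $B_1$ with $\osc_{B_\varrho}u\leq\varrho^{k-\eps_0}$ for $r\leq\varrho\leq1$. Then there is a solution $v$ on $\G_k$, defined in $B_r$, with $|u-v|\leq Cr^{k+\delta}$ in $B_r$.
\end{Lem}

\begin{proof}
We use induction on $s$; the case $s\leq k$ is trivial. Let $s>k$, and let $\eps_0',\delta'$ be the constants for $\G_{s-1}$. We may assume that $r$ is small. Both $s$ and $k-1+p/(2-p)$ exceed $k$, so \eqref{central} holds with some $\gamma>k$.

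Put $\delta_1=\vartheta(\gamma-k)/2$, fix $\nu>0$ with $(1-\nu)(k+\delta_1)\geq k+\delta_1/2$, and let
\[
\eps_0=\min\{\delta_1,\eps_0',\nu\delta'/2\},\qquad R=r^{1-\nu}.
\]
Apply Lemma \ref{lem:quot} to $(u-u(0))/(R/a)^{k-\eps_0}$, rescaled from $B_{R/a}$. Its hypothesis holds with $\eps=CR^{\gamma-k}$. We obtain a solution $v_1$ on $\G_{s-1}$ with
\[
|u-v_1|\leq CR^{k+\delta_1}\leq Cr^{k+\delta_1/2}\qquad\text{in }B_R.
\]
In particular, $\osc_{B_\varrho}v_1\leq C\varrho^{k-\eps_0}$ for $r\leq\varrho\leq R$. The induction hypothesis, rescaled to $B_R$, gives a solution $v$ on $\G_k$ with
\[
|v_1-v|\leq CR^{k-\eps_0}(r/R)^{k+\delta'}\leq Cr^{k+\nu\delta'/2}\qquad\text{in }B_r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grad}]
Let $\osc_{B_1}u\leq1$, and let $\alpha_1$ be a H\"older exponent for gradients of $p$-harmonic functions in $\R^m$. Use Lemmas \ref{lem:almost} and \ref{lem:approx} with $k=1$ and $\eps=\min\{\eps_0,\alpha_1\delta/4\}$. For small $r$ they give a $p$-harmonic function $v$ in $B_r\subset\R^m$ with $|u-v|\leq Cr^{1+\delta}$ and $\osc v\leq Cr^{1-\eps}$. Let $\ell$ be the affine Taylor polynomial of $v$ at $0$, and let $\varrho=r^{1+\delta/2}$. Then
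\[
\sup_{B_\varrho}|u-\ell|\leq Cr^{1+\delta}+Cr^{1-\eps}(\varrho/r)^{1+\alpha_1}\leq C\varrho^{1+\alpha}
\]
for some $\alpha>0$. The same holds about every point of $B_{3/4}$. The theorem follows from the characterization of H\"older classes by polynomial approximation \cite[Chapter 5]{FS}.
\end{proof}

We shall also need uniform estimates where the gradient does not vanish.

\begin{Lem}\label{lem:nondeg}
For $\kappa>0$ there is $a>0$ with the following property. If $u$ is a solution with $\osc_{B_1}u\leq1$ and $|\X u(0)|\geq\kappa$, then $\kappa/2\leq|\X u|\leq C$ in $B_a$ and $\|\X\X u\|_{C^{0,1/2}(B_a)}\leq C$.
\end{Lem}

\begin{proof}
The first assertion follows from Theorem \ref{thm:grad}. Suppose that $\X u$ is bounded in $C^{0,\alpha}(B_a)$. Fix $x\in B_{a/2}$ and put $\varrho_j=2^{-j-2}a$. Let $h_j$ solve the constant coefficient equation $\dvh(D\A(\X u(x))\X h_j)=0$ in $B_{\varrho_j}(x)$, with boundary values $u$. By Taylor's formula for $\A$, the quadratic mean of $\X u-\X h_j$ over this ball is at most $C\varrho_j^{2\alpha}$. H\"ormander's estimates \cite{Hor} and scaling give
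\[
|\X^l(h_{j+1}-h_j)|\leq C\varrho_j^{2\alpha+1-l}\qquad\text{in }B_{\varrho_{j+2}}(x),\quad l=2,3.
\]
If $\alpha<1/2$, summation gives $|\X^2h_j|\leq C\varrho_j^{2\alpha-1}$ in $B_{\varrho_{j+1}}(x)$. So $\X u$ is bounded in $C^{0,2\alpha}$ on a smaller ball, by Campanato's criterion. After finitely many steps we may take $\alpha=3/4$. Then $|\X^3h_j|\leq C\varrho_j^{-1/2}$, so on $B_{\varrho_{j+1}}(x)$ the function $\X u$ is within $C\varrho_j^{3/2}$, in quadratic mean, of a polynomial of homogeneous degree one. We conclude by \cite[Chapter 5]{FS}.
\end{proof}

Define the normalized oscillation and the vertical oscillation of $u$ by
\[
\Phi(r)=r^{-2}\osc_{B_r}u,\qquad\V(r)=\sup\{|u(x)-u(y)|:x,y\in B_r,\ \pi_1x=\pi_1y\}.
\]

\begin{Lem}\label{lem:decay}
Assume {\rm(E)}. There is $\theta\in(0,1/12)$ such that every bounded solution in $B_r$ satisfies
\begin{equation}\label{decay}
\Phi(\theta r)\leq\tfrac12\Phi(r)+C\big(r^{-1}|\X u(0)|+r^{-2}\V(r/6)\big).
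\end{equation}
\end{Lem}

\begin{proof}
We may take $r=1$. Choose $\theta$ with $C(6\theta)^{2+\beta}\leq\theta^2/4$, where $C,\beta$ are as in (E). If \eqref{decay} fails for every constant, there is a sequence of solutions with $\Phi(1)=1$, $\Phi(\theta)>1/2$ and $|\X u(0)|+\V(1/6)\to0$. By Theorem \ref{thm:grad}, a subsequence converges in $B_{1/6}$, after subtracting constants, to a Euclidean $p$-harmonic function with a critical point at $0$. By (E) the limit has $\Phi(\theta)\leq1/4$, which is a contradiction.
\end{proof}

\section{H\"older continuity of the vertical derivatives}\label{sec:two}

In this section $\G$ has step two, and we prove the following.

\begin{Thm}\label{thm:two}
Assume {\rm(E)}. There is $\beta>0$ such that every bounded solution in $B_1$ satisfies $\|\T u\|_{C^{0,\beta}(B_{1/2})}\leq C\osc_{B_1}u$.
\end{Thm}

We denote by $K(u,B)$ the closed convex hull of the essential range of $\T u$ on a ball $B$. The three lemmas of this section do not use (E).

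\begin{Lem}\label{lem:bdd}
Every bounded solution in $B_1$ satisfies $\|\T u\|_{L^\infty(B_{1/2})}\leq C\osc_{B_1}u$. If solutions $u_j$ converge to $u$ locally uniformly in a ball $B$, then $\T u_j\to\T u$ in $L^2_{\rm loc}(B)$. If also $B'\Subset B''\Subset B$, any given neighbourhood of $K(u,B'')$ contains $K(u_j,B')$ for large $j$.
\end{Lem}

\begin{proof}
Let $T\in V_2$ with $|e^T|=1$, and write $\Delta_h=\Delta_h^T$. Since $1+p/(2-p)>2=s$, we can use \eqref{iter} with $\iota=1$ and $\gamma>s$. Letting $j\to\infty$ there, for normalized $u$ we get
\begin{equation}\label{Tbound}
Tu(x)\leq\sup_{B_{CH^\nu}(x)}\Delta_Hu+CH^{\gamma/2-1}\qquad\text{for a.e. }x\in B_{1/2}.
\end{equation}
The same holds for $-u$, and this proves the first assertion.

Apply \eqref{Tbound} locally to $u_j$, let $j\to\infty$ and then $H\to0$. Since $\Delta_Hu$ is an average of $Tu$, we get $\limsup_j\sup_{B'}Tu_j\leq\sup_{B''}Tu$. As $T$ is arbitrary, the last assertion follows.

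Finally, $\X u$ and $\Delta_hu$ are locally bounded, so \eqref{diff} gives $\|\X\Delta_hu\|_{L^2}\leq Ch^{p/2-1}$ on compact sets. By \eqref{transl}, locally,
\[
\|\Delta_{2h}u-\Delta_hu\|_{L^2}=\tfrac12\|\Delta_hu(\cdot\,e^{hT})-\Delta_hu\|_{L^2}\leq Ch^{(p-1)/2}.
\]
Summing, $\|Tu-\Delta_hu\|_{L^2}\leq Ch^{(p-1)/2}$. This holds uniformly for the $u_j$, which gives the convergence in $L^2_{\rm loc}$.
\end{proof}

\subsection{The truncation argument}

\begin{Lem}\label{lem:DG}
For $\kappa,\sigma>0$ there is $\lambda>0$ with the following property. Let $u$ be a solution with $\osc_{B_2}u\leq1$, let $K=K(u,B_1)$ and $c\in K\cup(-K)$, and put
\[
f=|\T u-c|^2,\qquad S=\max_{y\in K}|y-c|^2.
\]
Let $0\leq t_0<S$. Suppose that $|y|\geq\kappa$ for all $y\in K$ with $|y-c|^2\geq t_0$, and that $|\{f\leq t_0\}\cap B_{1/2}|\geq\sigma|B_{1/2}|$. Then $f\leq S-\lambda(S-t_0)$ a.e.\ in $B_{1/4}$.
\end{Lem}

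\begin{proof}
We show that for some $N>1$, all $t\geq t_0$ and all $0<r<R\leq3/4$,
\begin{equation}\label{DG}
\int_{B_r}|\X(f-t)^+|^2\leq\frac C{(R-r)^{2N}}\int_{B_R}|(f-t)^+|^2 .
\end{equation}
The lemma follows from \eqref{DG} by De Giorgi's iteration, with the Sobolev and Poincar\'e inequalities \cite{CDG,Jer}; see \cite{LU} or \cite[Section 4]{Zhong}. All radii in that iteration are of unit size, so the power $2N$ affects only the constants.

\emph{Regularization.} Let $u_\eps$ minimize $\int_{B_{3/2}}(\eps^2+|\X v|^2)^{p/2}$ with boundary values $u$. By strict convexity, $u_\eps\to u$ in $L^p$ as $\eps\to0$. The function $u_\eps(x)+\eps x'$ is a solution on $B_{3/2}\times\R$, in the group $\G\times\R$, and its gradient has length at least $\eps$. Apply Section \ref{sec:prev}, Theorem \ref{thm:grad} and Lemma \ref{lem:bdd} in that group. We find that $u_\eps$ is smooth, that $\X u_\eps$ and $\T u_\eps$ are uniformly bounded in $B_1$, and that $\T u_\eps\to\T u$ in $L^2(B_1)$. Moreover, for small $\eps$, we have $|\T u_\eps|\geq\kappa/2$ at the points of $B_{3/4}$ where $|\T u_\eps-c|^2\geq t_0$. It is therefore enough to prove \eqref{DG} for $u_\eps$, with constants independent of $\eps$.

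Put
\[
\xi=\X u_\eps,\qquad w=\T u_\eps,\qquad\mu=(\eps^2+|\xi|^2)^{1/2},\qquad A=\mu^{p-2}\xi.
\]
The matrix $DA=\partial A/\partial\xi$ has eigenvalues between $(p-1)\mu^{p-2}$ and $\mu^{p-2}$. Since $V_2$ is central, $\dvh(DA\,\X w_l)=0$ for each $l$. Let $z=(|w-c|^2-t)^+$, and let $\eta$ be a cut-off function supported in $B_{3/4}$. Testing with $\eta^2z(w_l-c_l)$ and summing over $l$, we get
\begin{equation}\label{caccT}
\int\mu^{p-2}\eta^2\big(z|\X w|^2+|\X z|^2\big)\leq CI,\qquad I:=\int\mu^{p-2}|\X\eta|^2z^2 .
\end{equation}
It remains to remove the singular weight from $I$.

\emph{An estimate for the Hessian.} For compactly supported Lipschitz $\phi\geq0$, we claim that
\begin{equation}\label{boch}
\int\mu^{p-2}|\X\xi|^2\phi^2\leq C\int\mu^p|\X\phi|^2+C\int\mu^{p-1}|\X w|\phi^2 .
\end{equation}
Indeed, with summation over $i$ and $j$,
\[
(p-1)\mu^{p-2}|\X\xi|^2\leq X_jA_i\,X_j\xi_i=X_jA_i\,X_i\xi_j+X_jA_i\,[X_j,X_i]u_\eps .
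\]
Multiply by $\phi^2$ and integrate. In the first term, integrate by parts in $X_i$, and use $\sum_iX_iX_jA_i=\sum_i[X_i,X_j]A_i$, which is bounded by $C\mu^{p-2}|\X w|$. In the second term, integrate by parts in $X_j$ and use $|w|\leq C|\X\xi|$. Both terms are bounded by
\[
C\int\mu^{p-1}\big(|\X w|\phi^2+|\X\xi|\,\phi|\X\phi|\big),
\]
and Young's inequality gives \eqref{boch}.

\emph{Removal of the weight.} Take $\phi=\mu^{-\delta}\eta z$ in \eqref{boch}. Since $|\X\mu|\leq|\X\xi|$, we can fix $\delta\in(0,1/2)$ so small that the term containing $\X\mu$ is absorbed. Where $\eta z\neq0$, we have $|\X\xi|\geq|w|/C\geq\kappa/C$. Put $J=\int\mu^{p-2-2\delta}\eta^2z^2$. As $\mu$ and $z$ are bounded, \eqref{boch} and \eqref{caccT} give
\[
J\leq C\int\mu^{p-2}|\X(\eta z)|^2+C\int\mu^{p-2}|\X w|\eta^2z^2\leq CI+C(IJ)^{1/2}.
\]
Hence $J\leq CI$. Now let $N=1+(2-p)/(2\delta)$ and $\eta=\psi^N$, where $\psi$ is a cut-off function between $B_r$ and $B_R$. By H\"older's inequality,
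\[
I=N^2\int\mu^{p-2}\psi^{2N-2}|\X\psi|^2z^2\leq N^2J^{1-1/N}\Big(\int|\X\psi|^{2N}z^2\Big)^{1/N}.
\]
Thus $I\leq C\int|\X\psi|^{2N}z^2$. Since $\mu^{p-2}\geq1/C$, \eqref{caccT} now gives \eqref{DG}.
\end{proof}

For a compact convex set $K$, let $h_K(e)=\max_{y\in K}y\cdot e$. The mean width of $K$ is the average of $h_K(e)+h_K(-e)$ over unit vectors $e$. It increases with $K$ and lies between $C^{-1}\diam K$ and $\diam K$. We denote by $\omega(r)$ the mean width of $K(u,B_r)$, and put $W(r)=\|\T u\|_{L^\infty(B_r)}$.

\begin{Lem}\label{lem:osc}
For $\kappa>0$ there is $\lambda\in(0,1)$ such that $\omega(1/4)\leq(1-\lambda)\omega(1)$ for every solution with $\osc_{B_2}u\leq1$ and $W(1)\geq\kappa$.
\end{Lem}

\begin{proof}
Let $K=K(u,B_1)$, $K'=K(u,B_{1/4})$, $W=W(1)$ and $D=\diam K$; we may assume $D>0$. Suppose that for some point $c$, with $R=\max_K|y-c|\geq D/2$, we have
\begin{equation}\label{cut}
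|y-c|\leq(1-\lambda')R\qquad\text{for all }y\in K',
\end{equation}
where $\lambda'=\lambda'(\kappa)>0$. Choose a unit vector $e_0$ with $c+Re_0\in K$. Then $h_{K'}(e)\leq h_K(e)-\lambda'R/2$ for all unit $e$ with $e\cdot e_0\geq1-\lambda'/2$. So \eqref{cut} implies the assertion.

\emph{Case 1: $D\leq W/2$.} Then $|y|\geq\kappa/2$ on $K$. Cover $K$ by a bounded number of balls of radius $D/4$ centred in $K$. For one of the centres $c$, we have $|\T u-c|\leq D/4$ on a definite fraction of $B_{1/2}$. Lemma \ref{lem:DG}, with $t_0=D^2/16\leq R^2/4$, gives \eqref{cut}.

\emph{Case 2: $D>W/2$.} Take $y_0\in K$ with $|y_0|=W$, and let $c=-y_0$, so that $R=2W$. Let $t_0=(4-\sigma^2)W^2$, with $\sigma\in(0,1)$ to be chosen. Note that $|y-c|^2\geq t_0$ implies $|y|\geq\kappa/2$. If $|\T u-c|^2\leq t_0$ on a fraction at least $\sigma$ of $B_{1/2}$, Lemma \ref{lem:DG} again gives \eqref{cut}. Otherwise, by the parallelogram law,
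\begin{equation}\label{near}
\big|\{|\T u-y_0|>\sigma W\}\cap B_{1/2}\big|<\sigma|B_{1/2}| .
\end{equation}
Under \eqref{near}, $\diam K'$ tends to zero with $\sigma$, uniformly in $u$. Indeed, by Lemma \ref{lem:bdd}, a limit of such solutions as $\sigma\to0$ has constant $\T u$ in $B_{1/2}$, and the last assertion of that lemma applies. Since $\omega(1)\geq\kappa/C$ in this case, we can fix $\sigma=\sigma(\kappa)$ so that \eqref{near} implies $\omega(1/4)\leq\omega(1)/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}
Let $\osc_{B_1}u\leq1$. By translation and scaling, it is enough to show that $\omega(r)\leq Cr^\beta$ for $r\leq1/4$. By Lemma \ref{lem:bdd} and integration along the centre,
\begin{equation}\label{WV}
W(r/2)\leq C\Phi(r),\qquad\V(r/6)\leq Cr^2W(r/2).
\end{equation}
Let $\theta$ be as in Lemma \ref{lem:decay}, and fix $\kappa>0$ small. For each $r\leq1/2$ with $\Phi(r)>0$, at least one of the following occurs.
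\begin{enumerate}
\item[(a)] $|\X u(0)|\geq\kappa r\Phi(r)$. By Lemma \ref{lem:nondeg}, the equation $\dvh(D\A(\X u)\X T_lu)=0$ is uniformly elliptic in $B_{ar}$. Hence $\omega(\varrho)\leq C(\varrho/r)^{\alpha}\omega(r/2)$ for $\varrho\leq r/2$, with some $\alpha>0$.
\item[(b)] $W(r/2)\geq\kappa\Phi(r)$. By Lemma \ref{lem:osc}, $\omega(\theta r/2)\leq(1-\lambda)\omega(r/2)$.
\item[(c)] Neither (a) nor (b) holds. By \eqref{decay} and \eqref{WV}, $\Phi(\theta r)\leq\frac34\Phi(r)$, if $\kappa$ was chosen small enough.
\end{enumerate}
Let $r_j=\theta^j/2$. Suppose that (a) fails at $r_0,\dots,r_{j-1}$, and that (b) holds at exactly $i$ of these radii. Since $\Phi(\theta r)\leq\theta^{-2}\Phi(r)$ always, we have
\[
\omega(r_j/2)\leq C(1-\lambda)^i\qquad\text{and}\qquad\omega(r_j/2)\leq C\Phi(r_j)\leq C\theta^{-2i}(3/4)^{j-i}.
\]
Fix $\nu>0$ with $\theta^{-2\nu}(3/4)^{1-\nu}<1$. We use the first bound if $i\geq\nu j$ and the second otherwise. This gives $\omega(r_j/2)\leq Cr_j^\beta$ for some $\beta\in(0,\alpha]$. This estimate holds up to and including the first radius $r_j$ at which (a) occurs, if there is one. For smaller radii it follows from (a). \qed

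\section{$C^{1,1}$-regularity of weak solutions}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:main}}
The step of $\G$ is again arbitrary. We first obtain estimates at the origin, for a solution normalized by
\[
\osc_{B_1}u\leq1,\qquad r_*:=|\X u(0)|\leq1.
\]
For $0<\varrho<1$, consider the vector of difference quotients
\[
\tau(\varrho)=\big(\Delta^{T_l}_{\varrho^2}u(0)\big)_l .
\]

\emph{Scales above $r_*^{1+\nu}$.} Let $\eps_0,\delta$ be as in Lemma \ref{lem:approx} with $k=2$, and let $\beta$ be as in Theorem \ref{thm:two} for $\G_2$. Put $\nu=\delta/4$ and $\eps=\min\{\eps_0,\nu\beta/2\}$. Let $\varrho_0$ be a small constant, let $\varrho>0$ satisfy $r_*^{1+\nu}\leq\varrho\leq\varrho_0$, and define $r\geq r_*$ by $\varrho=r^{1+\nu}$. Lemmas \ref{lem:almost} and \ref{lem:approx} give a solution $v$ on $\G_2$ with
\[
|u-v|\leq Cr^{2+\delta}=C\varrho^2r^{\delta/2}\quad\text{in }B_r,\qquad\osc_{B_r}v\leq Cr^{2-\eps}.
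\]
By Theorem \ref{thm:two}, $|\T v-\T v(0)|\leq Cr^{\nu\beta-\eps}$ in $B_{3\varrho}$. It follows that, for some $\sigma>0$,
\begin{equation}\label{tauv}
|\tau(\varrho')-\T v(0)|\leq C\varrho^\sigma\qquad\text{for }\varrho/2\leq\varrho'\leq\varrho,
\end{equation}
and therefore
\begin{equation}\label{cauchy}
|\tau(\varrho')-\tau(\varrho)|\leq C\varrho^\sigma\qquad\text{for }\varrho/2\leq\varrho'\leq\varrho.
\end{equation}
Summing \eqref{cauchy} over the dyadic scales between $\varrho$ and $\varrho_0$, we get $|\tau(\varrho)|\leq C$. By \eqref{tauv}, $|\T v|\leq C$ in $B_{3\varrho}$. So the vertical oscillation of $v$ in $B_\varrho$ is at most $C\varrho^2$, and the same is true of $u$.

Thus $\V(\varrho)\leq C\varrho^2$ for all positive $\varrho\in[r_*,1]$, the case $\varrho>\varrho_0$ being trivial. Lemma \ref{lem:decay} now gives $\Phi(\theta\varrho)\leq\frac12\Phi(\varrho)+C$ in this range. By iteration,
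\begin{equation}\label{quad}
\osc_{B_\varrho}u\leq C\varrho^2\qquad\text{for }r_*\leq\varrho\leq1 .
\end{equation}

\emph{Scales below $r_*^{1+\nu}$.} Suppose $r_*>0$. By \eqref{quad}, Lemma \ref{lem:nondeg} applies to $u(r_*x)/(Cr_*^2)$, with a universal $\kappa$. It yields
\begin{equation}\label{hess}
|\X\X u(0)|\leq C,\qquad|\tau(\varrho)-\T u(0)|\leq C(\varrho/r_*)^{1/2}\quad\text{for }\varrho<ar_*.
\end{equation}
If $\varrho<r_*^{1+\nu}$, then $\varrho/r_*<\varrho^{\nu/(1+\nu)}$. Hence, after decreasing $\sigma$, \eqref{cauchy} holds for all sufficiently small $\varrho$, whatever the value of $r_*$.

\emph{Conclusion.} Let $u$ be any solution with $\osc_{B_1}u\leq1$. By Theorem \ref{thm:grad}, translation and scaling, these estimates hold at every point of $B_{3/4}$. The function $\X u$ is continuous, and by \eqref{hess} its horizontal derivatives are bounded on the open set where it does not vanish. So it is Lipschitz along horizontal curves, and $\|\X\X u\|_{L^\infty(B_{3/4})}\leq C$.

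By \eqref{cauchy}, the quotients $\Delta_h^{T_l}u$ converge uniformly as $h\to0$, and $|T_lu-\Delta_h^{T_l}u|\leq Ch^{\sigma/2}$. Since $u$ is $1/s$-H\"older continuous in the Euclidean metric, for $x,y\in B_{1/2}$ and small $h$ we have
\[
|T_lu(x)-T_lu(y)|\leq Ch^{\sigma/2}+Ch^{-1}d(x,y)^{1/s}.
\]
The choice $h=d(x,y)^{1/(2s)}$ completes the proof of \eqref{main}. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}
Let $z=\pi_1x\in\R^m$, and let $t$ be a nonzero linear function of the coordinates of the second layer. Then $\X t=Jz$ for an antisymmetric matrix $J\neq0$. We rotate the basis of $V_1$ and rescale $t$, so that $J$ consists of $2\times2$ diagonal blocks and zeros, with $(Jz)_1=-z_2$ and $(Jz)_2=z_1$. Let $R$ be the diagonal matrix that changes the sign of the first coordinate of each block. Let $R'=\operatorname{diag}(1,1,-1,\dots,-1)$. Then $RJ=-JR$ and $R'J=JR'$.

For $\Lambda>1$, let $v$ minimize $\int_{|z|<1}|\nabla v+Jz|^p\,dz$ with boundary values $\Lambda z_1z_2$. Then $u=t+v(z)$ is a solution in $\{|z|<1\}\subset\G$, with
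\[
\X u=\xi(z):=\nabla v+Jz.
\]
By uniqueness, $v\circ R=-v$ and $v\circ R'=v$. Consequently $\xi$ maps the $(z_1,z_2)$-plane into itself, and $\xi(ye_2)=g(y)e_1$ for a scalar function $g$.

Let $\Lambda\to\infty$. By \eqref{hold} and Theorem \ref{thm:grad}, $v/\Lambda$ converges in $C^1_{\rm loc}$ to the $p$-harmonic function $v_0$ with boundary values $z_1z_2$. This function is odd in $z_1$ and in $z_2$, and positive where $z_1,z_2>0$. By Hopf's lemma \cite{Vaz}, $\partial_1v_0(ye_2)$ has the sign of $y$. We may therefore fix $\Lambda$ so that
\[
g(-1/2)<0<g(1/2).
\]

Suppose that $\X\X u$ is continuous, so that $v\in C^2$, and write $S=D^2v$. Where $\xi\neq0$, the equation reads
\begin{equation}\label{nondiv}
\tr S+(p-2)\,\xi\cdot S\xi/|\xi|^2=0 .
\end{equation}
Let $y_0=\sup\{y<1/2:g(y)<0\}$. Then $g(y_0)=0$ and $g'(y_0)\geq0$, and there are $y_j\to y_0$ with $g(y_j)<0$. At the point $y_0e_2$ we have $RSR=-S$, so the diagonal entries of $S$ vanish there. Also $S_{12}=g'(y_0)+1\geq1$. Hence at this point
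\[
\partial_1\xi_1=0,\qquad\partial_1\xi_2=S_{12}+1\geq2 .
\]
It follows that for large $j$, the segment from $y_je_2$ to $y_je_2+|g(y_j)|e_1$ contains a point where $\xi_2=-\xi_1>0$. At that point $\xi/|\xi|=(e_2-e_1)/\sqrt2$. Letting $j\to\infty$ in \eqref{nondiv}, we get $(2-p)S_{12}=0$ at $y_0e_2$. This contradicts $S_{12}\geq1$. \qed

\subsection{Concluding Remarks}
\begin{enumerate}
\item For $m\geq3$ we have not reached the whole range $1<p<2$. The only missing ingredient is the Euclidean statement (E), which would follow from a quantitative $C^{2,\beta}$ form of \cite[Conjecture 1.1]{BDN}. Conversely, \eqref{main} in any one group of rank $m$ implies a Hessian bound in $\R^m$.
\item The case $p>2$ is not treated. There the planar examples of \cite{IM} already have unbounded Hessian.
\end{enumerate}

\section*{Appendix}

We prove (E) in $\R^m$ when $\eps=2-p>0$ is small, depending on $m$. The idea of following the quadratic part of a solution across scales is due to Lee and Lee and to Oh, who used it for $p>2$; see \cite{Oh} and the references there.

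For small $\eps$, the Calder\'on-Zygmund inequality applied to the regularized equation, as in \cite[Lemma 2.3]{Oh}, gives $\|v\|_{W^{2,2m}(B_{3/2})}\leq C\|v\|_{L^\infty(B_2)}$ for $p$-harmonic $v$. Moreover,
\[
\Delta v=\eps\,q[v]\quad\text{a.e.},\qquad q[v]=\nabla v\cdot D^2v\nabla v/|\nabla v|^2,
\]
with $q[v]=0$ where $\nabla v=0$. The constants below do not depend on $\eps$.

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\partial B_1)$. We first show that harmonic quadratic forms $P=\frac12x\cdot Sx$ satisfy
\begin{equation}\label{pos}\tag{A.1}
\int_{B_1}P\,q[P]\geq c_0\|P\|^2,\qquad c_0=c_0(m)>0.
\end{equation}
Let $S\neq0$ and $n=Sx/|Sx|$. Since $\tr S=0$, integration by parts gives
\[
\int_{\R^m}2P\,q[P]\,e^{-|x|^2/2}=\int_{\R^m}Sx\cdot\nabla q[P]\,e^{-|x|^2/2}=2\int_{\R^m}\big(|Sn|^2-(n\cdot Sn)^2\big)e^{-|x|^2/2}.
\]
This is positive, because $S$ has eigenvalues of both signs. Homogeneity and compactness give \eqref{pos}.

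Let $v(0)=0$ and $\nabla v(0)=0$, and put $v_r(x)=r^{-2}v(rx)$ for $r\leq1/4$. Let $P_r$ be the orthogonal projection of $v_r$ on the harmonic quadratic forms, and set
\[
a=a(r)=\|P_r\|,\qquad b=b(r)=\sup_{B_2}|v_r-P_r|.
\]
From $\Delta(v_r-P_r)=\eps q[v_r]$ we get
\begin{equation}\label{W2}\tag{A.2}
\|v_r-P_r\|_{W^{2,2m}(B_1)}\leq C(b+\eps a).
\end{equation}
Let $h$ be the harmonic function in $B_1$ with the boundary values of $v_r-P_r$. Then $\|v_r-P_r-h\|_{C^1(B_1)}\leq C\eps(a+b)$. Also $|h|\leq b$, the Taylor series of $h$ has no quadratic term, and $|h(0)|+|\nabla h(0)|\leq C\eps(a+b)$. Hence, for a fixed small $\theta$,
\begin{equation}\label{bdec}\tag{A.3}
b(\theta r)\leq b/4+C\eps(a+b).
\end{equation}
For a harmonic quadratic form $P$, Green's formula gives $r\frac d{dr}\langle v_r,P\rangle=\int_{B_1}P\Delta v_r$. Thus
\[
\langle P_r-P_{\theta r},P\rangle=\eps\int_\theta^1\int_{B_1}P(x)\,q[v_r](tx)\,dx\,\frac{dt}t ,
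\]
and in particular $\|P_r-P_{\theta r}\|\leq C\eps(a+b)$.

By \eqref{W2} and compactness, $(q[v_r]-q[P_r])/a\to0$ in $L^1(B_1)$ as $b/a+\eps\to0$. Take $P=P_r$ above and use \eqref{pos}. We find $c,\delta>0$ such that, for small $\eps$,
\[
a(\theta r)\leq(1-c\eps)a\qquad\text{whenever }b\leq\delta a.
\]
Let $F=a+\lambda b$, with $\lambda=\lambda(m)>0$ small. If $b\leq\delta a$, the last inequality and \eqref{bdec} give $F(\theta r)\leq(1-c\eps/2)F(r)$. If $b>\delta a$ and $\eps$ is small, then
\[
F(\theta r)\leq a+\lambda b/4+C\eps(a+b)\leq a+\lambda b/2\leq(1-c\eps/2)F(r).
\]
Iteration gives $F(r)\leq Cr^\beta\osc_{B_1}v$ for some $\beta>0$, which is (E).

\end{document}
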